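# Hyperbolization of Poincaré duality pairs, and a surface subgroup criterion without hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely presented, orientable, atoroidal Poincaré duality pair of dimension three with a boundary group of genus at least two comes from a compact hyperbolizable 3-manifold. Consequently, a finitely presented PD₃ group without ℤ² subgroups is the fundamental group of a closed hyperbolic 3-manifold if and only if it has one separable surface subgroup. No form of negative curvature is assumed. The Kleinian group is constructed directly from L²-cohomology.

## 1. Introduction

Wall's problem asks whether every finitely presented Poincaré duality group of dimension three (PD₃ group) is the fundamental group of a closed 3-manifold; see [Wa]. For groups without ℤ² subgroups it divides into two parts, as in Cannon's program. The first is *weak hyperbolization*: the group should be word-hyperbolic. The second is *Cannon's conjecture*: a word-hyperbolic group with 2-sphere boundary should be Kleinian.

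**Previous results.** Markovic [Ma] proved Cannon's conjecture for groups with enough quasi-convex surface subgroups to separate all pairs of boundary points. Haïssinsky [Ha] extended this to cubulated hyperbolic groups with planar boundary. A recent preprint of OpenAI [O1] gives a proof of Cannon's conjecture in full, and by Groves–Manning–Sisto [GMS] that conjecture implies its toral relative version. All these results assume hyperbolicity or relative hyperbolicity.

Without that assumption, Wall's problem has been solved for groups with an infinite cyclic normal subgroup (Bowditch [Bo3]) and for groups and pairs that fibre (Hillman–Kochloukova [HK], Bridson–Kielak–Kudlinska [BKK]). Weak hyperbolization is known for CAT(0) groups (Kapovich–Kleiner [KK2]). To my knowledge, both questions were open for PD₃ groups that split over a surface group, the algebraic analogue of Haken manifolds. We settle the atoroidal case.

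A pair $(G,\mathcal S)$ is *atoroidal* if every ℤ² subgroup of $G$ is conjugate into a member of $\mathcal S$.

**Theorem A.** *Let $(G,\mathcal S)$ be an orientable atoroidal PD₃ pair with $G$ finitely presented. Suppose that some member of $\mathcal S$ has genus at least two. Then $G$ is isomorphic to a geometrically finite Kleinian group, and $(G,\mathcal S)$ is the fundamental group pair of a compact aspherical 3-manifold and its boundary. In particular, $G$ is hyperbolic relative to the toral members of $\mathcal S$.*

**Theorem B.** *Let $G$ be a finitely presented PD₃ group with no ℤ² subgroup. The following are equivalent.*

1. *$G$ is the fundamental group of a closed hyperbolic 3-manifold.*
2. *$G$ has a separable closed surface subgroup.*
3. *A finite index subgroup of $G$ splits over a closed surface group.*

Here surfaces are aspherical. Theorem B removes hyperbolicity from Markovic's criterion and needs only one surface.

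Applied to a 3-manifold, Theorem A and Waldhausen's rigidity theorem give a new proof of Thurston's hyperbolization theorem when the boundary is incompressible and is not a union of tori. This proof uses no hierarchy and no skinning map. By [KK1], Theorem A also contains the torsion-free case of the Kapovich–Kleiner conjecture on carpet boundaries. We do not use [O1] or Perelman's theorem to prove Theorem A or the implications (2)⇒(3)⇒(1).

One step applies to every finitely presented group, and answers a question of Osin [Os], who proved the case of groups that map onto ℤ.

**Theorem C.** *A finitely presented group with positive first $\ell^2$-Betti number is a non-elementary convergence group. Hence it is acylindrically hyperbolic.*

The preprint [O2] on the four-dimensional Singer conjecture also concerns first $\ell^2$-Betti numbers. I know it only through its abstract and cannot compare its methods with Section 4.

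We do not solve Wall's problem in full. Pairs whose boundary consists only of tori are not covered, nor are closed groups not known to satisfy (2) or (3).

**Outline.** Let $\Omega$ be the $G$-cover of the boundary surface. Duality shows that the functions of finite energy on $G$ define a Lagrangian space of $L^2$ forms on $\Omega$. This lets us solve the $\bar\partial$-equation and assemble the components of $\Omega$ into Riemann spheres, whose stabilizers act by Möbius maps (Section 3). We must then show that one sphere contains all components of higher genus. We compactify $G$ (Section 4) and analyse the cut points (Sections 5 and 6). Components not separated by a cut point lie in one sphere, and cut points produce tori (Sections 7 and 8).

Section 3 descends from the Hilbert–Koebe–Courant approach to uniformization by the Dirichlet principle. Section 4 is a length–area argument; integration over connected level sets also appears in [O1]. Section 5 follows the cut point strategy of Bowditch [Bo2], Levitt and Swarup. Section 7 adapts the pushing argument of Bestvina–Mess [BM].

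## 2. Setting

Let $\mathcal S=(S_1,\dots,S_m)$ with $m\ge1$. The pair $(G,\mathcal S)$ is an orientable PD₃ pair if cap product with a class in $H_3(G,\mathcal S;\mathbb Z)$ gives isomorphisms
$$H^k(G;M)\cong H_{3-k}(G,\mathcal S;M),\qquad H^k(G,\mathcal S;M)\cong H_{3-k}(G;M)$$
for all $k$ and all modules $M$. We use these facts from [BE]:

- $G$ is torsion-free and of type FP.
- Each $S_i$ is an oriented PD₂ group, and $\sum_i[S_i]=0$ in $H_2(G;\mathbb Z)$.
- The double of $G$ along $\mathcal S$ is an orientable PD₃ group.

By [EML], $S_i=\pi_1\Sigma_i$ for a closed oriented surface $\Sigma_i$.

Assume from now on that $G$ is finitely presented. Give $\Sigma=\bigsqcup\Sigma_i$ any Riemannian metric, and put
$$\Omega=\bigsqcup_i G\times_{S_i}\widetilde\Sigma_i .$$
This is a Riemann surface on which $G$ acts freely and properly, with quotient $\Sigma$. Its components are called *sheets*, and $\Pi$ denotes the set of sheets. The genus of a sheet means the genus of its stabilizer.

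Triangulate $\Omega$ invariantly. Add finitely many orbits of edges and triangles, but **no vertices**, to obtain a simply connected simplicial complex $X$ with a free $G$-action. The 2-skeleton of a large Rips complex on the vertices will do. Fix a vertex $o$.

We regard functions on $\Pi$ as functions on vertices. A cochain is *relative* if it vanishes on $\Omega$. The relative 1-cocycles are exactly the cochains $\delta n$ with $n:\Pi\to\mathbb R$. A function $f$ on the vertices has *finite energy* if $\delta f$ is square-summable over the edges of $X$.

Let $M\subset\mathbb R^G$ be a subspace invariant under right translation. A chain or cochain $c$ has *coefficients in $M$* if $g\mapsto c(g\sigma)$ lies in $M$ for each simplex $\sigma$. Write $\mathbb RG$ for the finitely supported functions.

**Lemma 2.1.**

(a) *For $P\le G$, the $P$-invariant relative 1-cocycles supported on finitely many $P$-orbits of edges form a space isomorphic to $H_2(P;\mathbb R)$. In particular, if $\delta n$ has finite support then $n$ is constant.*

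(b) *If $w$ is a relative 1-cochain and $\delta w$ has finite support, then $w=\delta n+c$, where $n:\Pi\to\mathbb R$ and $c$ has finite support.*

(c) *For each edge path $\beta$ there is a 2-cochain $\zeta$ such that, for every $M\supset\mathbb RG$, the following are equivalent:*

- *$\beta=\partial b+z$, where $b,z$ have coefficients in $M$ and $z$ is supported in $\Omega$;*
- *$\zeta=\delta\theta$, where $\theta$ has coefficients in $M$.*

When these conditions hold, we call $\beta$ *$M$-fillable*.

*Proof.* The complex $X$ is the 2-skeleton of a contractible free $G$-complex, and $(X,\Omega)$ has no relative 0-cells.

The space in (a) is $H^1(G,\mathcal S;\mathbb R[P\backslash G])$. Apply duality and Shapiro's lemma.

Since $H^2(G,\mathcal S;\mathbb RG)=H_1(G;\mathbb RG)=0$, the map $H^1(G,\mathcal S;\mathbb R^G)\to H^1(G,\mathcal S;\mathbb R^G/\mathbb RG)$ is onto. This is (b).

For (c), let $\zeta$ represent the class in $H^2(G;\mathbb RG)$ dual to $[\beta]\in H_1(G,\mathcal S;\mathbb RG)$. Duality is natural in the coefficients. ∎

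## 3. Assembling the sheets into spheres

Let $\mathcal D$ be the space of smooth real functions $f$ on $\Omega$ such that
$$\sum_{g\in G}\|f\circ g-f(go)\|_{C^k(K)}^2<\infty$$
for all $k$ and all compact $K\subset\Omega$. The set $K$ may meet several sheets, so this condition couples different sheets.

The space $\mathcal D$ is $G$-invariant and contains the constants and $C_c^\infty(\Omega)$. It is closed under composition with smooth functions of several variables whose derivatives of each positive order are bounded.

Choose smooth probability measures $m_v$, equivariant in the vertex $v$ and compactly supported in the sheet of $v$. Put $\bar f(v)=\int f\,dm_v$. If $f\in\mathcal D$, then $\bar f$ has finite energy on $X$. For any $f$ with $df\in L^2$, the local Poincaré inequality gives
$$\|\delta\bar f\|_{\ell^2(\text{edges of }\Omega)}\le C\|df\|_{L^2(\Omega)}. \tag{3.1}$$

Let $E$ be the closure of $d\mathcal D$ in the space of real $L^2$ 1-forms on $\Omega$.

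**Lemma 3.1.** *There is an orthogonal decomposition $L^2\Lambda^1(\Omega)=E\oplus *E$.*

*Proof.* For $f\in\mathcal D$, the map
$$\Psi_f(x)=\big(f(g^{-1}x)-f(g^{-1}o)\big)_{g\in G}$$
from $\Omega$ to $\ell^2G$ is smooth. It is equivariant for the affine action with cocycle $h\mapsto\Psi_f(ho)$. So $d\Psi_f$ represents the restriction to $\Sigma$ of a class in $H^1(G;\ell^2G)$.

For $f,f'\in\mathcal D$, pair the two classes by the cup product and the inner product of $\ell^2G$. The resulting class in $H^2(G;\mathbb R)$ takes the value $\int_\Omega df\wedge df'$ on $[\Sigma]$. Since $[\Sigma]=0$ in $H_2(G)$,
$$\int_\Omega\alpha\wedge\alpha'=0\qquad(\alpha,\alpha'\in E). \tag{3.2}$$
Thus $E\perp *E$.

Let $\mathcal H$ be the space of $L^2$ harmonic 1-forms on $\Omega$. The Hodge decomposition gives
$$L^2\Lambda^1=\overline{dC_c^\infty}\oplus *\overline{dC_c^\infty}\oplus\mathcal H,\qquad E=\overline{dC_c^\infty}\oplus(E\cap\mathcal H).$$
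The reduced $L^2$-cohomology of $\Omega$ is concentrated in degree one, where its von Neumann dimension is $\dim_G\mathcal H=-\chi(\Sigma)$ [Lü, Chapter 1]. It therefore suffices to prove $\dim_G(E\cap\mathcal H)\ge-\chi(\Sigma)/2$.

The pair has resolutions by finitely generated projective modules. Hence its reduced $\ell^2$-cohomology sequence is weakly exact (Cheeger–Gromov; see [Lü, Theorem 1.21]):
$$0\to\bar H^1(G,\mathcal S)\to\bar H^1(G)\xrightarrow{r}\bar H^1(\Omega)\to\bar H^2(G,\mathcal S)\to\bar H^2(G)\to0.$$
Let $b_k$ be the $\ell^2$-Betti numbers of $G$. By duality the five dimensions are $b_2,b_1,-\chi(\Sigma),b_1,b_2$. So the closure of the image of $r$ has dimension $b_1-b_2=-\chi(\Sigma)/2$.

A class in $\bar H^1(G)$ is represented by $\delta u$ with $u$ of finite energy. Interpolate $u$ by an equivariant smooth partition of unity to obtain $f\in\mathcal D$. Then $\bar f-u\in\ell^2$.

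By (3.1), the map $df\mapsto[\delta\bar f]$ extends to a bounded equivariant map $E\to\bar H^1(\Omega)$. It kills $\overline{dC_c^\infty}$, and we have just seen that its image contains the image of $r$. This gives the required inequality. ∎

From now on we complexify $\mathcal D$ and $E$. By (3.2), $\|\alpha^{1,0}\|=\|\alpha^{0,1}\|$ for $\alpha\in E$. A $(0,1)$-form orthogonal to $E$ is also orthogonal to $*E$, and so vanishes. Therefore
$$\alpha\mapsto\alpha^{0,1}\ \text{ is an isomorphism }\ E\to L^2\Lambda^{0,1}(\Omega). \tag{3.3}$$

Let $\mathcal A$ consist of the bounded smooth functions $f$ for which there are uniformly bounded $f_n\in\mathcal D$ with $f_n\to f$ almost everywhere and $df_n\to df$ in $L^2$. By dominated convergence, $\mathcal A$ is a $G$-invariant algebra containing $C_c^\infty$. By (3.3), **every holomorphic element of $\mathcal A$ is locally constant**.

For a holomorphic map $F:\Omega\to\hat{\mathbb C}$, let $\Omega_F$ be the union of the sheets on which $F$ is nonconstant. Call $F$ a *chart* if it is injective on $\Omega_F\neq\emptyset$ and $\varphi\circ F\in\mathcal A$ for all $\varphi\in C^\infty(\hat{\mathbb C})$. Charts are preserved by precomposition with $G$ and by postcomposition with Möbius maps.

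**Proposition 3.2.** *Every sheet lies in $\Omega_F$ for some chart $F$. If two charts satisfy $\Omega_F\cap\Omega_{F'}\ne\emptyset$, then $\Omega_F=\Omega_{F'}$, and on this set they differ by a Möbius map.*

*Proof. Construction.* Fix $p\in\Omega$. Let $h$ be compactly supported in the sheet of $p$, smooth off $p$, and equal to $1/z$ in a holomorphic coordinate centred at $p$. Let $\eta$ be the smooth form equal to $\bar\partial h$ off $p$. By (3.3), there are $f_n\in\mathcal D$ with $df_n\to\alpha$ and $\alpha^{0,1}=-\eta$.

On each sheet $\alpha=df$ for some $f$, which is smooth by elliptic regularity. The function $h+f$ is meromorphic, with a single simple pole at $p$. By the Poincaré inequality, $f_n-\kappa_n\to f$ in $W^{1,2}_{\rm loc}$ for suitable locally constant functions $\kappa_n$.

Subtract a global constant from $f_n$ so that $\kappa_n=0$ on the sheet of $p$. Pass to a subsequence so that the convergence holds almost everywhere and $\kappa_n\to\kappa\in\hat{\mathbb C}$ on each sheet. Adding $\psi(f-f_n)$ for a cutoff $\psi$, we may assume that $f_n=f$ near $\operatorname{supp}h$.

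Put $F=h+f+\kappa$, with $F\equiv\infty$ on the sheets where $\kappa=\infty$. For $\varphi\in C^\infty(\hat{\mathbb C})$, the function $\varphi(h+f_n)$ differs from $\varphi(f_n)$ by a fixed element of $C_c^\infty$. So it lies in $\mathcal D$.

These functions converge to $\varphi\circ F$ almost everywhere. Their differentials converge to $d(\varphi\circ F)$ in $L^2$, because the Euclidean gradient of $\varphi$ is bounded and tends to zero at infinity. Thus $\varphi\circ F\in\mathcal A$.

*Injectivity.* Let $N(w)$ count the preimages of $w$ in $\Omega_F$. It is integrable on the sphere, since each $\varphi\circ F$ has finite Dirichlet integral. By (3.2),
$$\int_{\hat{\mathbb C}}N\,d\varphi\wedge d\varphi'=0$$
for all smooth $\varphi,\varphi'$. Taking $\varphi'$ to be a real coordinate function on the support of $\varphi$ shows that the distributional derivatives of $N$ vanish. So $N$ is constant almost everywhere.

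A small disc about $p$ maps bijectively onto a neighbourhood of $\infty$. The rest of $\Omega_F$ has image of finite Euclidean area, because $dF=dh+\alpha$ is square-integrable there. Hence $N=1$ almost everywhere. Since $F$ is open on $\Omega_F$, it is injective there.

*Uniqueness.* Take $q\in\Omega_F\cap\Omega_{F'}$. Normalize by Möbius maps so that both charts have a pole at $q$, with the same principal part.

By injectivity, $F$ is bounded on $\Omega_F$ outside a small disc about $q$. Choose $\varphi\in C^\infty(\hat{\mathbb C})$ equal to the identity on these bounded values. Define $F^\flat$ to be $F$ on $\Omega_F$ and $\varphi\circ F$ elsewhere. It is meromorphic, and equals $\varphi\circ F$ outside the small disc. Define $F'^\flat$ likewise.

The poles cancel in $k=F^\flat-F'^\flat$. So $k$ is a holomorphic element of $\mathcal A$, and is locally constant. This gives $\Omega_F=\Omega_{F'}$.

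The function $(k-k(q))(\varphi\circ F)$ also lies in $\mathcal A$. It is holomorphic, because it vanishes on the sheet of $q$. So it is locally constant, which forces $k=k(q)$ throughout $\Omega_F$. ∎

The sets $\Omega_F$ thus form a $G$-invariant partition of $\Omega$. The stabilizer $G_F$ of $\Omega_F$ has a representation
$$\rho:G_F\to\mathrm{PSL}_2(\mathbb C),\qquad F\circ g=\rho(g)\circ F\ \text{ on }\Omega_F.$$
It is **faithful and discrete**, because $G_F$ acts freely and properly on the open set $F(\Omega_F)$.

## 4. A compactification

This section does not use duality.

**Proposition 4.1.** *Let an infinite group $G$ act freely and cocompactly on a simply connected, locally finite simplicial 2-complex $X$. The action extends to a compact metric space $(\bar X,d)$ containing $X$ as a dense open set, with the following properties. Write $Y=\bar X\setminus X$.*

(i) *$\sum_\sigma\operatorname{diam}(\sigma)^2<\infty$, where $\sigma$ runs over the simplices.*

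(ii) *The finite energy functions that extend continuously to $\bar X$ are dense in the energy seminorm.*

(iii) *For every neighbourhood $N$ of a point $y\in Y$, any two vertices sufficiently close to $y$ are joined by an edge path in $N$.*

(iv) *For each $\varepsilon>0$ there is a finite set $\Phi(\varepsilon)\subset G$ such that, for $h\notin\Phi(\varepsilon)$ and $x\in\bar X$,*
$$d(x,ho)<\varepsilon\quad\text{or}\quad d(h^{-1}x,h^{-1}o)<\varepsilon.$$

Property (iv) says that the action is a convergence action. Property (i) implies that $\operatorname{diam}(gK)\to0$ as $g\to\infty$, for every compact $K\subset X$.

*Proof. Dipoles.* For an oriented edge $(a,b)$, its *dipole* is the function $u$ of least energy with $u(a)=0$ and $u(b)=1$. Extend it affinely over simplices. By truncation, $0\le u\le1$.

In the Hilbert space of square-summable coboundaries, $\delta u$ is a nonzero multiple of the vector representing $\delta f\mapsto f(b)-f(a)$. So the dipoles span a dense subspace.

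Let $t\in(0,1)$ not be a vertex value of $u$. The vertices with $u>t$ span a connected subcomplex. Otherwise, replacing $u$ by $t$ on a component not containing $b$ would lower the energy. Hence $\{u\ge t\}$ is connected, and likewise $\{u\le t\}$. Since $H_1(X)=0$, the Mayer–Vietoris sequence shows that the graph $\{u=t\}$ is **connected**.

*The metric.* Enumerate all dipoles and all barycentric coordinate functions as $f_1,f_2,\dots$. This family is $G$-invariant and has uniformly bounded energy. Put
$$d_0(x,x')=\sum_i2^{-i}|f_i(x)-f_i(x')|.$$
Let $d(x,x')$ be the infimum of the $d_0$-diameters of paths from $x$ to $x'$. Both metrics induce the topology of $X$, and they give the same diameter to each path-connected set. Each element of $G$ is uniformly continuous for both.

Let $\bar X$ be the $d$-completion. It contains $X$ as an open set, since $X$ is locally compact. Minkowski's inequality gives (i), and the dipoles give (ii). For (iii), take a path of small diameter and replace it by an edge path in the simplices it meets. These simplices are small by (i).

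*Grids.* Fix $\varepsilon>0$, and choose $n,l$ with $2^{-n}+2/l<\varepsilon/2$. Let $K\ni o$ be a finite connected subcomplex containing the supports of the barycentric coordinates among $f_1,\dots,f_n$ and the defining edges of the dipoles among them.

For each of these dipoles $u$ and each $1\le j\le l$, choose $t_{u,j}$ independently and uniformly in $((j-1)/l,j/l)$. The random *grid* is
$$\Lambda=K\cup\bigcup_{u,j}\{u=t_{u,j}\}.$$
Each level set meets $K$, so $\Lambda$ is almost surely connected. Every component of $X\setminus\Lambda$ has diameter less than $\varepsilon/2$.

*Compactness.* For a dipole $u$, Cauchy–Schwarz gives
$$\int_0^1\sum_{\sigma\cap\{u=t\}\ne\emptyset}\operatorname{diam}\sigma\,dt=\sum_\sigma\operatorname{osc}_\sigma(u)\operatorname{diam}\sigma<\infty.$$
A connected graph with summable edge diameters is totally bounded, since removing finitely many edges leaves finitely many components, all small. So almost every grid is totally bounded. Every point of $X$ is within $\varepsilon/2$ of the grid. Hence $X$ is totally bounded and $\bar X$ is compact.

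*Convergence.* Take independent grids $\Lambda,\Lambda'$. If $K\cap hK=\emptyset$, the probability that $\Lambda$ meets $h\Lambda'$ is at most a constant times
$$\sum_{u,u'}\sum_\sigma\operatorname{osc}_\sigma(u)\operatorname{osc}_{h^{-1}\sigma}(u')+\sum_u\big(\operatorname{osc}_{hK}u+\operatorname{osc}_{h^{-1}K}u\big).$$
Here $u,u'$ run over the finitely many chosen dipoles. The oscillations are square-summable and the action is proper, so this tends to zero as $h\to\infty$.

For all but finitely many $h$ we can therefore choose connected grids with $\Lambda\cap h\Lambda'=\emptyset$. Then $h\Lambda'$ lies in a component $C$ of $X\setminus\Lambda$, and $h^{-1}\Lambda$ lies in a component $C'$ of $X\setminus\Lambda'$. In particular, $ho\in C$ and $h^{-1}o\in C'$.

The set $X\setminus C'$ is connected, being the union of $\Lambda'$ and its other complementary components. So $h(X\setminus C')$ is connected, misses $\Lambda$, and contains $ho$. It lies in $C$. Thus $X=C\cup hC'$, and taking closures proves (iv). ∎

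**Proof of Theorem C.** Apply the proposition to the universal cover of a finite 2-complex with fundamental group $G$. The limit set of the convergence action is $Y$.

If $Y$ is one point, each dipole $u$ has a limit $c$ at infinity. Subtract from $u-c$ its truncation to $[-\varepsilon,\varepsilon]$. The result has finite support and converges to $u$ in energy as $\varepsilon\to0$. So $b_1^{(2)}(G)=0$.

If $Y$ has two points, $G$ is virtually cyclic [Tu1], and again $b_1^{(2)}(G)=0$. Hence the action is non-elementary. Non-elementary convergence groups are acylindrically hyperbolic by Sun [Su]. ∎

## 5. Cuts

Return to the complex $X$ of Section 2, and compactify it as above. For $x\in Y$, a set of simplices is *$x$-thin* if it has no accumulation point in $Y\setminus\{x\}$. We use the same term for sets of group elements, identifying $g$ with $go$, and for sets of paths of bounded length.

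Identify $A\subset\Pi$ with the set of vertices in its sheets. Let $\delta A$ be the set of edges joining $A$ to $A^c=\Pi\setminus A$. Call $A$ an *$x$-cut* if $\delta A$ is $x$-thin. By 4.1(iii), its indicator is then constant on the vertices near each $y\in Y\setminus\{x\}$.

If $A$ is *proper*, meaning $A\ne\emptyset,\Pi$, then $\delta A$ is infinite by Lemma 2.1(a). So a proper cut determines its point $x$. We say that $x$ *separates* two sheets if some $x$-cut contains exactly one of them.

Two sets are *nested* if one of the four intersections formed from them and their complements is empty.

**Lemma 5.1.**

(a) *Proper cuts $A,A'$ at distinct points are nested. If $A\subset A'$, then $d(A,A'^c)>0$.*

(b) *If $A$ is proper and $d(gA,A^c)>0$, then $\bigcup_{k\ge0}g^{-k}A=\Pi$ and $\bigcap_{k\ge0}g^kA=\emptyset$.*

*Proof.* (a) Let the points be $x,x'$. Replace the cuts by complements if necessary, so that $A$ has no vertices near $x'$ and $A'$ has none near $x$. Then $\delta(A\cap A')$ has no accumulation point, so $A\cap A'=\emptyset$.

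A common accumulation point of $A$ and $A'$ would differ from $x$ and $x'$, and both sets would contain all vertices near it. Hence $d(A,A')>0$. The two partitions are distinct and proper, so only one of the four intersections is empty. This proves (a).

(b) Since $\delta A$ is infinite, $g\ne1$, so $g$ has infinite order. For any vertex $v$ and any $v'\in A$, we have $g^kv'\in gA$ for $k\geq1$, and $d(g^kv,g^kv')\to0$. So $g^kv\in A$ for large $k$. Apply the same argument to $g^{-1}$ and $A^c$. ∎

We need two results on ℝ-trees. An action is *nontrivial* if it has no global fixed point. It is *non-nesting* if no element maps an arc properly into itself.

- **Levitt [Le, Theorem 1].** Suppose a finitely presented group has a nontrivial non-nesting action by homeomorphisms on an ℝ-tree $T$. Then it has a nontrivial isometric action on an ℝ-tree $T_0$, such that a subgroup fixing an arc of $T_0$ fixes an arc of $T$. Finitely many given finitely generated subgroups that fix points of $T$ may be required to fix points of $T_0$.
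- **Rips; Bestvina–Feighn [BF, Theorem 9.5].** Suppose a finitely presented group has a nontrivial minimal isometric action on an ℝ-tree, with trivial arc stabilizers. Then the tree is a line or the group splits over a cyclic subgroup, possibly trivial.

**Proposition 5.2.** *Any two sheets are separated by only finitely many points.*

*Proof.* Suppose that infinitely many points separate $D$ from $D'$. By Lemma 5.1(a), after possibly exchanging the sheets, there are cuts $A_1\subset A_2\subset\cdots$ at distinct points $x_n$, all containing $D$ and missing $D'$. Put $U=\bigcup A_n$.

Nestedness passes to pointwise limits. So the translates of $U$ are nested with one another and with every $A_n$.

*The partition $\{U,U^c\}$ has trivial stabilizer.* Otherwise, after squaring, $gU=U$ for some $g\ne1$. By 4.1(iv), $g$ has at most two fixed points. For large $n$, therefore, $A_n$ and $gA_n$ are cuts at distinct points, both containing $D$ and missing $D'$. Replacing $g$ by its inverse if necessary, $gA_n\subset A_n$. Lemma 5.1 gives $\Pi=\bigcup_k g^{-k}A_n\subset U$, a contradiction.

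*If $A$ is a translate of $U$ or $U^c$, and $gA\subsetneq A$, then*
$$\bigcap_{k\ge0}g^kA=\emptyset. \tag{5.1}$$
To see this, suppose $gU\subsetneq U$. For large $n$, the set $A_n$ meets both $gU$ and its complement, while $D'$ lies in neither $A_n$ nor $gU$. Nestedness gives $gU\subset A_n\subset U$. Hence
$$d(gA_n,A_n^c)\ge d(gA_n,gA_{n+1}^c)>0.$$
Lemma 5.1(b) gives $\bigcap g^kU=\emptyset$ and $\bigcap g^{-k}U^c=\emptyset$. This proves (5.1).

*A tree.* Finitely many of the partitions $\{gU,gU^c\}$ have a dual tree, with one edge $e_g$ for each partition. Give the edges $e_g$, $g\in G$, positive summable lengths. The inverse limit of these finite metric trees under the edge collapses is an ℝ-tree. Its topology is the one it inherits as a subset of $[0,1]^G$, so $G$ acts on it by homeomorphisms.

Each sheet determines a point of this tree. Let $T$ be the union of the arcs between such points. Every nondegenerate arc meets the interior of some $e_g$, and $G$ permutes these edges freely.

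Suppose $g\ne1$ maps a nondegenerate arc $I\subset T$ into itself. After squaring, $g$ preserves the direction of $I$. If the interior of an edge $e$ meets $I$, so do the interiors of all $g^ke$, $k\ge0$. All but two of these edges lie in $I$, so we may assume that $e\subset I$.

Direct $I$ so that $ge$ follows $e$, and let $A$ be the set of sheets ahead of $e$. Then $gA\subsetneq A$. Extend $I$ forward to the point of a sheet. That sheet lies in every $g^kA$, contradicting (5.1).

So the action is non-nesting, with trivial arc stabilizers. Each $S_i$ fixes a point. There is no global fixed point: the stabilizers of $D$ and $D'$ fix distinct points, and neither fixes an arc.

Levitt's theorem gives a nontrivial isometric action on a tree $T_0$, with trivial arc stabilizers and with each $S_i$ fixing a point. Let $\hat G$ be the double of $G$. Glue copies of $T_0$ at these fixed points, following the Bass–Serre tree of the double. This gives a nontrivial isometric $\hat G$-action on an ℝ-tree with trivial arc stabilizers.

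Its minimal subtree is not a line, since a subgroup of index at most two in $S_1$ would fix that line. So $\hat G$ splits over a cyclic group. The vertex groups have infinite index, so their third homology vanishes by duality. Mayer–Vietoris gives $H_3(\hat G;\mathbb Z)=0$, a contradiction. ∎

For $x\in Y$, not being separated by $x$ is an equivalence relation on $\Pi$. Call its classes *$x$-classes*. Call $(e,x)$ a *crossing* if $x$ separates the sheets at the two ends of the oriented edge $e$. By Proposition 5.2, there are finitely many $G$-orbits of crossings.

**Lemma 5.3.** *Let $A$ be a proper $x$-class, and let $P$ be the stabilizer of $(x,A)$. Then $\delta A$ consists of finitely many $P$-orbits, $H_2(P;\mathbb R)\ne0$, and $A$ is an $x$-cut. Moreover,*
$$d(e,x)\to0\quad\text{as }e\to\infty,\ \text{over all crossings }(e,x). \tag{5.2}$$

*Proof.* If $e,e'$ leave $A$ and $g(e,x)=(e',x)$, then $gA=A$. So $\delta A$ consists of finitely many $P$-orbits. Lemma 2.1(a) gives $H_2(P;\mathbb R)\ne0$. In particular, the stabilizer of $x$ is not virtually cyclic.

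In a convergence group, a conical limit point is not a parabolic fixed point, and the stabilizer of a loxodromic fixed point is virtually cyclic [Tu1, Tu2, Bo1]. Since $G$ is torsion-free, $x$ is not conical.

It follows that $d(go,gx)\to0$ as $g\to\infty$. Indeed, suppose that $g_no\to a$ and $g_nx\to b\ne a$, with the $g_n$ distinct. Then 4.1(iv) gives $g_n^{-1}o\to x$, and $g_nz\to a$ for all $z\ne x$. This would make $x$ conical.

There are finitely many orbits of crossings, so (5.2) follows. It shows that $\delta A$ is $x$-thin. ∎

## 6. Blocks

A *block* is a maximal set of sheets no two of which are separated by any point of $Y$. The blocks partition $\Pi$. Fix a block $B$ with stabilizer $\Gamma$. There are finitely many $\Gamma$-orbits of vertices in $B$.

Let $A_x$ be the $x$-class containing $B$, and put $C_x=A_x^c$. Any two of the sets $C_x$ are disjoint or comparable, by Lemma 5.1(a). Each sheet outside $B$ belongs to at least one of them and to only finitely many. So the maximal nonempty $C_x$ partition $\Pi\setminus B$. We call them *branches*.

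If $C_x$ is a branch, then
$$B=A_x\setminus\bigcup\{C\subset A_x: C\text{ is a cut at a point }x'\ne x\}. \tag{6.1}$$
Indeed, every other branch occurs in this union. If one of these cuts $C$ met $B$, then $A_{x'}\subset C\subset A_x$, contradicting the maximality of $C_x$.

Thus $(x,A_x)$ determines $B$. Its stabilizer therefore lies in $\Gamma$. Let $W$ be the union of the sets $\delta C_x$ over all branches. Since crossings have finitely many $G$-orbits, (6.1) also shows that $W$ has finitely many $\Gamma$-orbits.

Choose a $\Gamma$-equivariant map $\tau$ from $W$ to the vertices of $B$. If $e$ has an endpoint in $B$, take $\tau(e)$ to be that endpoint. Choose $R\ge1$ bounding the graph distance between $\tau(e)$ and $\tau(e')$ whenever $e,e'\in W$ lie in one triangle.

A *jump* is an edge path of length at most $R$ with both ends in $B$. There are finitely many $\Gamma$-orbits of jumps.

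**Lemma 6.1.** *Let $\omega\in Y$, and let $\mathcal J$ be an $\omega$-thin set of jumps. Any two vertices of $B$ are joined by a concatenation of edges of $\Omega$ and jumps outside $\mathcal J$.*

*Proof.* We may assume that $\mathcal J$ is closed under reversal. Let $n:B\to\{0,1\}$ be the indicator of the sheets reachable in this way from a given vertex. We extend $n$ to a real function on $\Pi$ whose coboundary has $\omega$-thin support. Its level sets are then $\omega$-cuts, so it is constant on $B$, as required.

Put $\nu(e)=n(\tau(e))$ for $e\in W$. Call a triangle *bad* if $\nu$ takes different values on two of its edges. A bad triangle lies within bounded graph distance of a jump in $\mathcal J$. So the bad triangles form an $\omega$-thin set.

Let $C_x$ be a branch with $x\ne\omega$. The relative cochain $\nu\cdot\delta1_{C_x}$ is closed except on the bad triangles with an edge in $\delta C_x$. These form a set that is both $x$-thin and $\omega$-thin, hence finite. Lemma 2.1(b) gives
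$$\nu\cdot\delta1_{C_x}=\delta n_x+c_x$$
with $c_x$ finitely supported. If there are no such bad triangles, take $c_x=0$.

The support of $\delta n_x$ is $x$-thin, so $n_x$ is constant on $A_x$. Normalize this constant to zero, and set $n=n_x$ on $C_x$. If $C_\omega$ is a branch, set $n=0$ there.

Suppose $e\in W$ has an endpoint $v\in C_x$, where $x\ne\omega$ and $c_x(e)=0$. Then $n(v)=\nu(e)$. The same equality holds for an endpoint in $B$. Hence $\delta n$ is supported on three kinds of edges:

- edges belonging to $\mathcal J$;
- edges of $\delta C_\omega$;
- edges of $\operatorname{supp}c_x$ with an endpoint in $C_x$, for some $x$.

The first two kinds form $\omega$-thin sets. Suppose distinct edges $e_i$ of the third kind converge to $z\in Y$. Each $c_x$ has finite support, so we may assume that the corresponding branches $C_{x_i}$ are distinct.

Each $\delta C_{x_i}$ contains an edge of a bad triangle, and a triangle meets at most three branches. These triangles therefore converge to $\omega$. By (5.2), $x_i\to\omega$.

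On the other hand, for large $i\ne j$, property 4.1(iii) joins a vertex of $C_{x_i}$ to a vertex of $C_{x_j}$ by a path close to $z$. This path contains an edge of $\delta C_{x_i}$. By (5.2), $x_i\to z$. Hence $z=\omega$. ∎

## 7. Square-summable fillings

We will push each jump to infinity while avoiding a given point $\omega\in Y$. The next lemma controls the iteration. As before, identify $g$ with $go$. Put
$$d_g(x,x')=d(g^{-1}x,g^{-1}x'),\qquad O_\eta(g)=\{x\in\bar X:d_g(x,\omega)\ge\eta\}.$$

**Lemma 7.1.** *There are finite sets $\Phi_k\subset G$ and numbers $t_k>0$, independent of $\omega$, with the following property. Call $(g,h)$ a step of type $k$ for $\omega$ if*
$$d_g(h,\omega)>1/k\quad\text{and}\quad g^{-1}h\notin\Phi_k.$$
*In any chain $g_0,g_1,\dots$ of steps of types at most $k$, the terms are distinct, and $g_n\in O_{t_k}(g_0)$ for all $n\ge1$.*

*Proof.* First suppose $d_g(h,\omega)\ge t$ and $g^{-1}h\notin\Phi(t/2)$. By 4.1(iv), every $x$ satisfies $d_g(x,h)<t/2$ or $d_h(x,g)<t/2$. Applying this to $\omega$, and then to $x\in O_t(h)$, gives
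$$d_h(g,\omega)<t/2,\qquad O_t(h)\subset\{x:d_g(x,h)<t/2\}. \tag{7.1}$$

Consequently, for each $\eta>0$ there is $\eta'\in(0,\eta]$, independent of $\omega$, such that
$$h\in\{g\}\cup O_\eta(g)\quad\Longrightarrow\quad O_\eta(h)\subset O_{\eta'}(g). \tag{7.2}$$
Indeed, (7.1) handles all but finitely many values of $g^{-1}h$, and uniform continuity handles the rest.

Set $t_0=1$. Given $t_{k-1}$, put
$$\eta=\min\{t_{k-1},1/(2k)\},\qquad t_k=\eta',\qquad \Phi_k=\Phi(t_k/2)\cup\{1\}.$$
By (7.1), a step $(g,h)$ of type $k$ satisfies
$$g\notin\{h\}\cup O_{t_k}(h),\qquad \{h\}\cup O_{t_k}(h)\subset O_\eta(g). \tag{7.3}$$

Assign a type to each step of the chain. We prove $g_n\in O_{t_k}(g_0)$ by induction on $k$, and then on $n$. If there is no step of type $k$, use $t_k\le t_{k-1}$.

Otherwise let $(g_i,g_{i+1})$ be the first such step. Induction on $k$ gives $g_i\in\{g_0\}\cup O_\eta(g_0)$. Induction on $n$, followed by (7.3) and (7.2), gives
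$$g_n\in\{g_{i+1}\}\cup O_{t_k}(g_{i+1})\subset O_\eta(g_i)\subset O_{t_k}(g_0).$$

Finally, suppose a chain closes up. Rotate it so that its first step has the largest type $k$. Then $g_0\in\{g_1\}\cup O_{t_k}(g_1)$, contradicting (7.3). ∎

**Proposition 7.2.** *Every jump is $\ell^2G$-fillable.*

*Proof.* For $y\in Y$, let $M_y$ be the space of functions on $G$ that vanish near $y$. It contains $\mathbb RG$, and it is right-invariant by 4.1(i). Let $\beta_1,\dots,\beta_r$ represent the $\Gamma$-orbits of jumps. It suffices to fill these.

*Step 1: each $\beta_i$ is $M_y$-fillable for every $y\in Y$.*

For $\omega\in Y$, the set of $h$ for which $(1,h)$ is not a step of any type is $\omega$-thin. By Lemma 6.1, the ends of $\beta_i$ are joined by a *detour*, consisting of edges of $\Omega$ and jumps $h\beta_j$ for which $(1,h)$ is a step.

The same detour works for nearby $\omega$, with the same types. Since $Y$ is compact, finitely many detours suffice for all $\omega$ and $i$. Let $k$ bound their types. Choose a finite subcomplex $K$ in which each detour is homologous to its $\beta_i$.

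Fix $y$. Let $L$ be the union of $K$ and all $gK$ with $d(g,y)\ge t_k$. By 4.1(i), $L$ misses a neighbourhood of $y$.

Let $c$ be a finitely supported relative 1-cochain that is closed on $L$. We claim that $c(\beta_i)=0$.

Suppose $gK\subset L$ and $c(g\beta_j)\ne0$. Translate by $g$ the detour for $\beta_j$ with $\omega=g^{-1}y$. Since $c$ is closed on $gK$ and vanishes on $\Omega$, it is nonzero on some jump $gh\beta_{j'}$ of this detour. The pair $(g,gh)$ is a step for $y$ of type at most $k$.

If $c(\beta_i)\ne0$, start at $g=1$ and repeat. By Lemma 7.1, every element $g$ obtained satisfies $gK\subset L$, so the process continues forever. By the same lemma, these elements are distinct. This contradicts the finite support of $c$, and proves the claim.

By linear algebra, the functional $c\mapsto c(\beta_i)$ on finitely supported relative cochains therefore factors through $c\mapsto(\delta c)|_L$. So there is a possibly infinite 2-chain $b$, supported in $L$, with $\beta_i-\partial b$ supported in $\Omega$. This is an $M_y$-filling.

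*Step 2: patching.*

Let $\zeta$ be the 2-cochain associated with $\beta_i$ in Lemma 2.1(c). By Step 1 and compactness, there are finitely many open sets $N_a\subset\bar X$ covering $Y$, and cochains $\theta_a$ that satisfy $\delta\theta_a=\zeta$ and vanish on the edges in $N_a$. Since $X$ is simply connected, $\theta_1-\theta_a=\delta f_a$ for some function $f_a$.

Choose Lipschitz functions $\psi_a$ with support in $N_a$ and with sum one near $Y$. They have finite energy by 4.1(i). Put
$$\theta=\theta_1-\delta\Big(\sum_a\psi_af_a\Big),$$
so that $\delta\theta=\zeta$.

Let $y\in Y\cap N_{a_0}$. Only indices $a$ with $y\in N_a$ contribute near $y$. For these, $\delta(f_{a_0}-f_a)=0$ near $y$. By 4.1(iii), $f_{a_0}-f_a$ equals a constant $\kappa_a$ on the vertices near $y$. Hence, near $y$,
$$\theta=\delta\sum_a\psi_a(f_{a_0}-f_a)=\sum_a\kappa_a\,\delta\psi_a,$$
which is square-summable. By compactness, $\theta\in\ell^2$. Lemma 2.1(c) finishes the proof. ∎

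## 8. Proofs of Theorems A and B

By Lemma 6.1, any two vertices $v,v'$ of $B$ are joined by a concatenation of jumps. Proposition 7.2 therefore gives a square-summable 1-chain $z(v,v')$, **supported in $\Omega$**, such that
$$u(v')-u(v)=\langle\delta u,z(v,v')\rangle \tag{8.1}$$
for all $u$ of finite energy on $X$. By (3.1) and the definition of $\mathcal A$, this identity and its translates also hold for $u=\bar f$ with $f\in\mathcal A$.

**Lemma 8.1.** *The block $B$ lies in a single set $\Omega_F$. Hence $\Gamma\le G_F$.*

*Proof.* Choose a vertex $v$ of $B$ and a chart with $v\in\Omega_F$. Suppose that $F$ has a constant value $w$ on the sheet of another vertex $v'$ of $B$.

Points of the sphere have zero capacity. So there are smooth functions $0\le\varphi_n\le1$ with $\varphi_n(w)=1$, whose supports shrink to $w$ and whose Dirichlet integrals tend to zero.

For $f_n=\varphi_n\circ F\in\mathcal A$, we have $\bar f_n(v')=1$ and $\bar f_n(v)\to0$. Injectivity and conformal invariance give $\|df_n\|_2\to0$. This contradicts (8.1) and (3.1). ∎

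**Lemma 8.2.** *If $C_x$ is a branch, the stabilizer $P$ of $(x,A_x)$ is isomorphic to ℤ².*

*Proof.* By (6.1) and Lemma 8.1, $\rho$ embeds $P$ as a torsion-free Kleinian group. By Lemma 5.3, $H_2(P;\mathbb R)\ne0$. It therefore suffices to show that $\rho(P)$ is elementary.

Otherwise $P$ contains a free group $Q$ of rank two. Let $\mu$ be the uniform probability measure on a basis of $Q$ and its inverses. By Kesten's theorem, $\mu$ acts with norm less than one on the square-summable chains of $\Omega$.

Fix a vertex $v$ of $B$, and put $z_\mu=\sum_s\mu(s)z(v,sv)$. For $g\in Q$, set
$$a_n(u,g)=\sum_{q\in Q}\mu^{*n}(q)\,u(gqv).$$
By (8.1), $a_{n+1}(u,g)-a_n(u,g)=\langle\delta u,g\mu^{*n}z_\mu\rangle$. Summing gives
$$\lim_n\big(a_n(u,g)-a_n(u,1)\big)=\langle\delta u,w_g\rangle,\qquad w_g=z(v,gv)+(g-1)\sum_{n\ge0}\mu^{*n}z_\mu. \tag{8.2}$$
The chain $w_g$ is square-summable and supported in $\Omega$. Formula (8.2) holds both for finite energy $u$ and for $u=\bar f$ with $f\in\mathcal A$.

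By (5.2), $qv\to x$ as $q\to\infty$ in $Q$. Also $\mu^{*n}\to0$ pointwise. So the limit in (8.2) vanishes when $u$ has finite energy and extends continuously to $\bar X$. By 4.1(ii), it vanishes for all finite energy $u$. By (3.1), it then vanishes for $\bar f$ with $f\in\mathcal A$.

Apply this to $f=\varphi\circ F$. It shows that every weak limit of the probability measures
$$\sum_q\mu^{*n}(q)\,\rho(q)_*F_*m_v$$
on $\hat{\mathbb C}$ is $\rho(Q)$-invariant. A non-elementary Kleinian group preserves no probability measure on the sphere. This is a contradiction. ∎

**Proof of Theorem A.** Take $B$ to be the block of a sheet of genus at least two. Let $C_x$ be a branch, and let $P\cong\mathbb Z^2$ be as in Lemma 8.2.

By atoroidality, $P$ stabilizes a sheet $D$. This sheet has genus one, and $P$ has finite index in its stabilizer. Both $\delta1_{C_x}$ and $\delta1_{\{D\}}$ belong to the space in Lemma 2.1(a), which has dimension one. So $\{D\}$ equals $C_x$ or $A_x$. Since $A_x$ contains a sheet of higher genus, $C_x=\{D\}$.

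Thus $B$ contains every sheet of genus at least two. It follows that $\Gamma=G$. By Lemma 8.1, $\rho$ is a discrete faithful representation of all of $G$.

The set $\Omega_F$ contains no sheet of genus one. Such a sheet is conformally $\mathbb C$, so its image would omit only one point of the sphere. Hence
$$N=\big(\mathbb H^3\cup F(\Omega_F)\big)/\rho(G)$$
is a 3-manifold whose boundary consists of the surfaces $\Sigma_i$ of genus at least two.

The stabilizer of each sheet of genus one is a parabolic group of rank two. Distinct such sheets give distinct parabolic points. Otherwise their stabilizers would share a finite index subgroup, and Lemma 2.1(a) would make the coboundaries of their indicators proportional. That is impossible, since there is a third sheet.

So the toral members of $\mathcal S$ are the full groups of distinct cusps of $N$. Remove disjoint open neighbourhoods of these cusps. The result is a connected aspherical manifold $N_0$ with compact boundary $\Sigma$ and fundamental group pair $(G,\mathcal S)$.

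Finally, $[\partial N_0]=0$ in $H_2(N_0;\mathbb Z/2)=H_2(G;\mathbb Z/2)$. Thus $H_3(N_0,\partial N_0;\mathbb Z/2)\ne0$, so $N_0$ is compact. In particular, $\rho(G)$ is geometrically finite, and its cusps are exactly those removed. ∎

**Proof of Theorem B.** (1)⇒(2). Kahn–Markovic [KM] supply a quasi-Fuchsian surface subgroup, and it is separable by Agol [Ag].

(2)⇒(3). A surface subgroup $S$ has infinite index. Duality gives
$$H^1(G;\mathbb F_2[S\backslash G])\cong H_2(S;\mathbb F_2)\ne0,$$
so the pair $(G,S)$ has at least two ends. Scott's theorem [Sc] states that, for finitely generated $G$ and $S$ with $S$ separable, this implies that a finite index subgroup of $G$ splits over $S$.

(3)⇒(1). Pass to an orientable finite index subgroup $G'$ that is a nontrivial finite graph of groups with surface edge groups. Splitting a PD₃ group along PD₂ subgroups makes each vertex group, with its incident edge groups, a PD₃ pair [BE, §8; DD, §V.8]. The vertex groups are finitely presented, because $G'$ and the edge groups are. There is no ℤ² subgroup, so Theorem A applies to every vertex pair.

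By the Dehn–Nielsen theorem, the edge isomorphisms are induced by homeomorphisms of boundary surfaces. Gluing gives a closed atoroidal Haken manifold with fundamental group $G'$. It is hyperbolic by Thurston's theorem [Ka].

Mostow rigidity, applied to a normal subgroup of finite index in $G$, now gives a discrete cocompact action of $G$ on $\mathbb H^3$ with finite kernel. Since $G$ is torsion-free, the action is free. ∎
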